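# Hölder continuity of the gradient for the parabolic ∞-Laplacian equation, in the interior and up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We consider the evolution $u_t=|Xu|^{\gamma-2}\sum_{i,j}X_iu\,X_ju\,X_iX_ju$, $\gamma\ge0$, associated with linearly independent vector fields $\{X_i\}_{i=1}^n$ on $\mathbb R^n$. It includes the normalized and the non-normalized parabolic ∞-Laplacian equations. We prove in theorem A that, in every dimension, a viscosity solution has a Hölder continuous spatial gradient and is Hölder continuous in time with every exponent less than one. We prove in theorem C that this regularity extends to the lateral boundary when the boundary and the data are $C^2$. In particular, in every dimension the absolutely minimizing Lipschitz extension of $C^2$ data on a $C^2$ domain belongs to $C^{1,\alpha}(\bar\Omega)$.*

## §1. Introduction

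Aronsson [A] introduced absolutely minimizing Lipschitz extensions (AMLE) together with their equation
$$\Delta_\infty u:=\sum_{i,j=1}^n u_{x_i}u_{x_j}u_{x_ix_j}=0. \tag{1.1}$$
Jensen [J] identified AMLE with the viscosity solutions of (1.1), called ∞-harmonic functions, and proved their uniqueness. Crandall-Evans-Gariepy [CEG] characterized them by comparison with cones. For vector fields satisfying Hörmander's condition, Wang [W] showed that an AMLE solves
$$\Delta_\infty^{(X)}u:=\sum_{i,j}X_iu\,X_ju\,X_iX_ju=0, \tag{1.2}$$
and proved uniqueness on Carnot groups.

The central remaining question was regularity. In the plane, Savin [S] proved that ∞-harmonic functions are $C^1$, and Evans-Savin [ESa] that they are $C^{1,\alpha}$. Evans-Smart [ESm] proved differentiability in all dimensions. An interior $C^{1,\alpha}$ estimate in all dimensions was obtained in the recent preprint [O]. This leaves two basic problems.

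The first concerns the evolution
$$u_t=|Xu|^{\gamma-2}\,\Delta_\infty^{(X)}u,\qquad \gamma\ge0 . \tag{1.3}$$
In the Euclidean case it was studied by Crandall-Wang [CW] for $\gamma=2$, by Juutinen-Kawohl [JK] for $\gamma=0$, and by Portilheiro-Vázquez [PV] for intermediate values. The interior theory gave Lipschitz continuity in $x$ and Hölder continuity in $t$. For the corresponding $p$-Laplacian flows with $p<\infty$, Hölder continuity of the gradient is due to Jin-Silvestre [JS] and Imbert-Jin-Silvestre [IJS], but their proofs need diffusion in all directions. To our knowledge, continuity of the gradient for (1.3) was unknown for every $n\ge2$.

The second concerns the boundary. Wang-Yu [WY] proved that planar ∞-harmonic functions with $C^2$ data are $C^1$ up to the boundary. For $n\ge3$ only differentiability at boundary points was known ([WY], [H1]). Hong [H2] showed that $C^1$ data do not suffice for continuity of the gradient.

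We solve both problems. Throughout, $n\ge 2$ and $X_i=\sum_j a_{ij}(x)\partial_j$ for $1\le i\le n$, where the matrix $S=(a_{ij})\in C^2(\bar B_1)$ is invertible. Thus $Xu=S\,Du$. This is Hörmander's condition of step one, and locally it covers all Riemannian manifolds.

**Definition 1.1.** A unit vector $\nu$ is *admissible* for $(x,p)$ if $S(x)p=|S(x)p|\,\nu$. For such $\nu$, with the convention $0^0=1$, set
$$\sigma=|Sp|^{\gamma/2}S^T\nu,\qquad f=|Sp|^{\gamma}\sum_{i,j,l}\nu_i\nu_j\,(X_ia_{jl})\,p_l .$$
If $p\ne0$, these are functions $\sigma(x,p)$ and $f(x,p)$, and (1.3) reads $u_t=\langle D^2u\,\sigma,\sigma\rangle+f$.

**Definition 1.2.** A continuous function $u$ is a *viscosity subsolution* of (1.3) if, whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at a point,
$$\phi_t\le\langle D^2\phi\,\sigma,\sigma\rangle+f$$
holds there for some $\nu$ admissible for $(x,D\phi)$. It is a *viscosity solution* if both $u$ and $-u$ are subsolutions.

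For $\gamma=0$ and $S=I$ this is the definition of [JK]. Our first theorem is the following.

**Theorem A.** *There is $\alpha=\alpha(n,\gamma)\in(0,1)$ with the following property. Let $u\in C(\bar B_1\times[-1,1])$ be a viscosity solution of (1.3) in $B_1\times(-1,1)$. Then $u$ is differentiable in $x$, and for all $(x,t),(y,s)\in B_{1/2}\times(-\frac12,\frac12)$ and all $\beta\in(0,1)$,*
$$|Du(x,t)|\le C,\qquad |Du(x,t)-Du(y,s)|\le C\big(|x-y|^\alpha+|t-s|^{\alpha/2}\big), \tag{1.4}$$
$$|u(x,t)-u(x,s)|\le C_\beta|t-s|^\beta . \tag{1.5}$$
*Here $C$ depends only on $n$, $\gamma$, $\|S\|_{C^2}$, $\|S^{-1}\|_\infty$ and $\|u\|_\infty$, and $C_\beta$ depends also on $\beta$.*

Scaling gives a Liouville theorem.

**Corollary B.** *Let $u$ be a viscosity solution of $u_t=|Du|^{-2}\Delta_\infty u$ on $\mathbb R^n\times\mathbb R$. If $|u(x,t)|\le C(1+|x|+|t|^{1/2})^k$ for some $0\le k<1+\alpha(n,0)$, then $u$ is an affine function of $x$ alone.*

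Now we turn to the boundary. An open set $\Omega$ satisfies the *ball condition with radius $r_0$* if every point of $\partial\Omega\cap B_1$ lies on the boundaries of two balls of radius $r_0$, one in $\Omega$ and one in its complement. Write
$$Q_R=(\Omega\cap B_R)\times(-R,R),\qquad \bar Q_R=(\bar\Omega\cap\bar B_R)\times[-R,R].$$

**Theorem C.** *Let $\Omega$ satisfy the ball condition with radius $r_0$, and let $g\in C^2(\bar B_1\times[-1,1])$. Let $u\in C(\bar Q_1)$ be a viscosity solution of (1.3) in $Q_1$, with $u=g$ on $(\partial\Omega\cap B_1)\times(-1,1)$. Then (1.4) and (1.5) hold on $\bar Q_{1/2}$, with some $\alpha=\alpha(n,\gamma)>0$. The constants depend also on $r_0$ and $\|g\|_{C^2}$.*

Applied to stationary solutions, theorem C gives

**Corollary D.** *Let $\Omega\subset\mathbb R^n$ be a bounded $C^2$ domain and $g\in C^2(\mathbb R^n)$. Let $\{X_i\}_{i=1}^n$ be $C^2$ and linearly independent near $\bar\Omega$. If $u\in C(\bar\Omega)$ is a viscosity solution of (1.2) with $u=g$ on $\partial\Omega$, then $u\in C^{1,\alpha}(\bar\Omega)$ for some $\alpha=\alpha(n)>0$. In particular, this holds for the AMLE of $g$.*

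We use the interior elliptic estimate as a known result, in the following form.

**Theorem 1.3** ([ESa] for $n=2$, [O] for $n\ge3$). *There are $\alpha_n\in(0,1)$ and $C_n$ such that every bounded ∞-harmonic function $h$ on $B_1\subset\mathbb R^n$ satisfies*
$$\|Dh\|_{C^{\alpha_n}(B_{1/2})}\le C_n\operatorname{osc}_{B_1}h .$$

The proofs have three steps.

(i) We prove (1.5), which beats the exponent $\frac12$ given by parabolic scaling. A large time derivative forces a large second derivative along the gradient. We exploit this by doubling the variables with a penalty of $\cosh$ type, chosen to cope with the singularity of (1.3) at $Du=0$. This is a viscosity counterpart of Bernstein's method, which was used for time derivatives of $p$-Laplacian flows in [LLYZ].

(ii) By (i) and Jensen's auxiliary equation, each time slice is within $O(r^{1+\delta})$ of an ∞-harmonic function at every scale $r$.

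(iii) We prove a pointwise $C^{1,\beta}$ estimate on a flat boundary. As in Krylov's boundary estimate [K], we reduce the oscillation of the normal difference quotient. Since differences of solutions satisfy no Harnack inequality, we use cones in thin boxes aligned with the gradient.

Steps (i)–(iii) do not use theorem 1.3. It enters only in §5. We do not obtain the optimal exponent $\alpha$, and we do not treat vector fields of step two or higher.

The paper is arranged as follows. §2 contains the Lipschitz estimates, §3 the estimate in time, and §4 the comparison with ∞-harmonic functions. Theorem A is proved in §5. The half ball is treated in §6, and theorem C is proved in §7.

## §2. Lipschitz estimates

In §§2–5 we work under the assumptions of theorem C. Theorem A is the case $B_1\subset\Omega$.

By homogeneity, $|\sigma|\le C|p|^{\gamma/2}$, $|f|\le C|p|^{1+\gamma}$ and $\sigma\cdot p\ge c|p|^{1+\gamma/2}$. Moreover, if $p\ne0$ and $|p-p'|\le|p|/2$, then
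$$\frac{|\sigma(x,p)-\sigma(y,p')|}{|p|^{\gamma/2}}+\frac{|f(x,p)-f(y,p')|}{|p|^{1+\gamma}}\le C\Big(|x-y|+\frac{|p-p'|}{|p|}\Big). \tag{2.1}$$
Given $x_0$, a linear change of variables makes $S(x_0)=I$. This affects only the constants.

We use the theorem of sums ([CIL], theorems 3.2 and 8.3) as follows. Suppose that $u_1(x,t)-u_2(y,s)-\Phi$ has an interior maximum, with $\Phi\in C^2$, and let $\epsilon>0$. Then there are a limiting superjet $(a_1,p,M_1)$ of $u_1$ and a limiting subjet $(a_2,p',M_2)$ of $u_2$ with
$$(a_1,p)=(\Phi_t,D_x\Phi),\qquad (a_2,p')=-(\Phi_s,D_y\Phi),$$
such that for all $\xi,\eta\in\mathbb R^n$,
$$\langle M_1\xi,\xi\rangle-\langle M_2\eta,\eta\rangle\le \langle D^2_{x,y}\Phi\,(\xi,\eta),(\xi,\eta)\rangle+\epsilon(|\xi|^2+|\eta|^2).$$
If $s=t$ is a single variable, the same holds with $a_1-a_2=\Phi_t$. Since admissibility is a closed condition, the viscosity inequalities hold for limiting jets.

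**Lemma 2.1.** *Let $R<1$, $\xi\in\partial\Omega\cap\bar B_R$ and $|s|\le R$. Then $|u(x,s)-u(\xi,s)|\le C|x-\xi|$ for all $x\in\bar\Omega\cap\bar B_1$.*

**Proof.** Let $B_{r_0}(z)$ be the exterior ball at $\xi$, and let $d(x)=|x-z|-r_0$. Set
$$\psi=g+K(1-e^{-\lambda d})+M\big(|x-\xi|^2+(t-s)^2\big).$$
For $M$ large, $\psi\ge u$ on $\partial Q_1$.

For fixed $\lambda$ and large $K$, the vector $p=D\psi$ has $|p|\ge1$, and its direction is close to $Dd$. Hence $\sigma\cdot Dd\ge c|p|^{\gamma/2}$, and
$$\langle D^2\psi\,\sigma,\sigma\rangle+f\le|p|^\gamma\big[K\lambda e^{-\lambda d}(C-c\lambda)+C\big].$$
Choose $\lambda$ large and then $K$ large. The right side is then less than $\psi_t$, so $u-\psi$ has no interior maximum, and $u\le\psi$. Take $t=s$, and apply the same argument to $-u$. ∎

**Lemma 2.2.** *For $R<1$ we have $|u(x,t)-u(y,t)|\le C|x-y|$ on $\bar Q_R$.*

**Proof.** We follow the method of Ishii-Lions [IL]. Fix $(x_0,t_0)\in\bar Q_R$ and assume $S(x_0)=I$. For $x,y\in\bar\Omega$ within a small distance $\delta_0$ of $x_0$, and $|t-t_0|\le\delta_0$, consider
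$$W=u(x,t)-u(y,t)-K\varphi(|x-y|)-M\big(D^2+(t-t_0)^2\big),\qquad D^2=|x-x_0|^2+|y-x_0|^2 .$$
We first take $\varphi(r)=r^{1/2}$, and then $\varphi(r)=r-r^{3/2}$. In both cases $\varphi'\ge\frac12$ on $(0,2\delta_0]$. We claim that $W\le0$ if $M$ is large and then $K\ge M$ is large.

Suppose that $W$ has a positive maximum. At the maximum point,
$$r=|x-y|>0,\qquad K\varphi(r)\le2\|u\|_\infty,\qquad MD^2\le|u(x,t)-u(y,t)| .$$
By lemma 2.1, $x,y\notin\partial\Omega$, and for large $M$ the maximum is interior.

Let $e=(x-y)/r$ and $P=K\varphi'(r)\ge1$. The gradients given by the theorem of sums are $Pe+O(MD)$. By (2.1), the corresponding vectors $\sigma$ and $\sigma'$ both equal $P^{\gamma/2}(e+O(D))$. Taking $\xi=\sigma$ and $\eta=-\sigma'$, and subtracting the two viscosity inequalities, we obtain
$$-CM\le P^\gamma\Big[K\varphi''(r)+C\,\frac{K\varphi'(r)}{r}D^2+CK\varphi'(r)+CM\Big].$$
Therefore
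$$|\varphi''(r)|\le C\Big(\frac{\varphi'(r)}r D^2+\varphi'(r)+1\Big). \tag{2.2}$$

For $\varphi=r^{1/2}$ we have $D^2\le2\|u\|_\infty/M$. So (2.2) fails when $M$ is large and $r$ is small, and $r$ is small when $K$ is large. Thus $W\le0$. Taking $(x,t)=(x_0,t_0)$, we see that $u$ is $\frac12$-Hölder in $x$ on each $\bar Q_R$.

For $\varphi=r-r^{3/2}$ this gives $D^2\le Cr^{1/2}/M$, and (2.2) fails again. The Lipschitz bound follows. ∎

## §3. Hölder continuity in time

**Proposition 3.1.** *For $R_0<1$ and $\beta\in(0,1)$, we have $|u(x,t)-u(x,s)|\le C_\beta|t-s|^\beta$ on $\bar Q_{R_0}$.*

**Proof.** Let $R_1=(1+R_0)/2$. By §2 there is $L\ge1+2\|u\|_\infty$ such that $u$ is $L$-Lipschitz in $x$ on $\bar Q_{R_1}$, and
$$|u(x,t)-u(y,s)|\le L(|x-y|+|t-s|)\quad\text{on }\bar Q_{R_1}\text{ whenever }x\text{ or }y\text{ lies on }\partial\Omega. \tag{3.1}$$
Fix $\tau_0\in(0,1)$ and define
$$K(R)=\max\Big\{\frac{|u(x,t)-u(x,s)|}{(|t-s|+\tau_0)^\beta}:\ (x,t),(x,s)\in\bar Q_R\Big\}.$$
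Let $R_0\le R<R'\le R_1$ and $\rho=R'-R$. We write $C_\rho$ for any quantity $C\rho^{-k}$ with $C$ and $k$ independent of $\tau_0$, $R$ and $R'$. It suffices to prove
$$K(R)\le\tfrac12K(R')+C_\rho . \tag{3.2}$$
Indeed, the standard iteration lemma ([G], lemma 6.1) then bounds $K(R_0)$ independently of $\tau_0$, and we let $\tau_0\to0$.

We may assume that $K:=K(R)$ exceeds both $\frac12K(R')$ and $8L$. Choose points $(x_0,t_0),(x_0,s_0)\in\bar Q_R$ with
$$J:=u(x_0,t_0)-u(x_0,s_0)=K\tau^\beta,\qquad \tau:=|t_0-s_0|+\tau_0\le2 .$$
Note that $0<J\le L$. Set
$$A=\frac{J}{4\tau},\qquad \lambda=\log\Big(1+\frac{2L}J\Big),\qquad \varepsilon=\frac{J}{4L\lambda},\qquad \varphi(z)=J\varepsilon\Big(\cosh\frac{|z|}\varepsilon-1\Big).$$
Then $A\ge L$ and $\lambda\ge1$. The function $L|z|-\varphi(z)$ is largest where $\sinh(|z|/\varepsilon)=L/J$. Hence
$$L|z|-\varphi(z)\le L\varepsilon\lambda=J/4 . \tag{3.3}$$
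Since $\beta<1$, we also have
$$2K(|t-s|+\tau_0)^\beta-A|t-s|\le M_\beta J \tag{3.4}$$
for all $t,s$, where $M_\beta$ depends only on $\beta$.

On $\bar Q_{R'}\times\bar Q_{R'}$ consider
$$W=u(x,t)-u(y,s)-\varphi(x-y)-A|t-s|-\chi,$$
where
$$\chi=\frac{(M_\beta+1)J}{\rho^2}\big(|x-x_0|^2+|y-x_0|^2+(t-t_0)^2+(s-s_0)^2\big).$$
We have $W(x_0,t_0,x_0,s_0)\ge3J/4$. By (3.3) and (3.4), $W<0$ if one of $|x|,|y|,|t|,|s|$ equals $R'$. By (3.1) and (3.3), $W\le J/4$ if $t=s$, or if $x$ or $y$ lies on $\partial\Omega$. So the maximum of $W$ is attained at an interior point with $t\ne s$.

Apply the theorem of sums there. Put $\varpi=\operatorname{sign}(t-s)$ and
$$Q=J\cosh\frac{|x-y|}{\varepsilon},\qquad \theta=\frac{J}{2Q}\in\big(0,\tfrac12\big].$$
The first and second derivatives of $\chi$ are bounded by $C_\rho J$, and $D^2\varphi(x-y)\le(Q/\varepsilon)I$. Thus
$$a_1,\,a_2=\varpi A+O(C_\rho J),\qquad p,\,p'=D\varphi(x-y)+O(C_\rho J),$$
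$$\langle M_1\xi,\xi\rangle-\langle M_2\eta,\eta\rangle\le\frac Q\varepsilon|\xi-\eta|^2+C_\rho J(|\xi|^2+|\eta|^2).$$
Also $|p|,|p'|\le L$. For suitable admissible unit vectors,
$$a_1\le\langle M_1\sigma,\sigma\rangle+f,\qquad a_2\ge\langle M_2\sigma',\sigma'\rangle+f', \tag{3.5}$$
where $\sigma,\sigma',f,f'$ are bounded.

**Claim 3.2.** *$J+|\sigma-\sigma'|+|f-f'|\le C_\rho\theta$.*

We have $Q\le|D\varphi|+J\le C_\rho$, so $J=2Q\theta\le C_\rho\theta$. Moreover,
$$|x-y|\le\varepsilon\log(2Q/J)\le C_\rho\varepsilon\lambda\le C_\rho J\le C_\rho\theta .$$
Suppose that $Q\ge C_\rho'J$, with $C'_\rho$ large. Then $|p|\ge Q/2$ and $|p-p'|\le C_\rho J\le|p|/2$, so the claim follows from (2.1). Otherwise $\theta\ge1/(2C'_\rho)$, and the claim follows from the boundedness of $\sigma,\sigma',f,f'$.

Now multiply the second inequality in (3.5) by $(1-\varpi\theta)^2$ and subtract it from the first. On the left we get
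$$a_1-(1-\varpi\theta)^2a_2\ge A(2\theta-\theta^2)-C_\rho J\ge A\theta-C_\rho\theta .$$
On the right we take $\xi=\sigma$ and $\eta=(1-\varpi\theta)\sigma'$, and use claim 3.2. The result is
$$A\theta\le C_\rho\Big(\frac{Q\theta^2}\varepsilon+\theta\Big)=C_\rho\,\theta\,(2L\lambda+1).$$
So $A\le C_\rho\lambda$. Since $4A=K^{1/\beta}J^{1-1/\beta}$, this gives
$$K^{1/\beta}\le C_\rho\,J^{1/\beta-1}\log(1+2L/J)\le C_\rho .$$
This proves (3.2) and the proposition. ∎

## §4. Comparison with ∞-harmonic functions

We recall the following facts from [J] (see also [L]). Let $U$ be a bounded open set.

- Continuous data on $\partial U$ that are Lipschitz have a unique ∞-harmonic extension $h$, and $h$ has the same Lipschitz constant as the data.
- ∞-harmonic functions on $U$ satisfy the comparison principle.
- For each $\mu>0$ there is a viscosity solution $h_\mu$ of Jensen's auxiliary equation
$$\min\{|Dv|-\mu,\ -\Delta_\infty v\}=0\quad\text{in }U,$$
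with $h_\mu=h$ on $\partial U$ and $|D(h_\mu-h)|\le2\mu$ a.e.

The last bound comes from the approximating equations $-\Delta_pv=\mu^{p-1}$ and $\Delta_pv=0$, by testing with the difference of their solutions and letting $p\to\infty$.

**Proposition 4.1.** *Let $\delta=1/(8+4\gamma)$ and $(x_0,t_0)\in\bar Q_{3/4}$, and assume $S(x_0)=I$. For small $r$, let $U=\Omega\cap B_r(x_0)$, and let $h$ be ∞-harmonic in $U$ with $h=u(\cdot,t_0)$ on $\partial U$. Then*
$$|u(\cdot,t_0)-h|\le Cr^{1+\delta}\quad\text{in }U .$$

**Proof.** By symmetry it suffices to bound $u-h$ from above. Subtracting a constant, we may assume $|h|\le Cr$. Take $\mu=r^\delta$ and $\kappa=r^{\delta-1}$, and set $w=h_\mu-\kappa h_\mu^2$. Then $w$ is $C$-Lipschitz on $\bar U$, and $|w-h|\le Cr^{1+\delta}$.

For small $r$ we have $\frac12\le1-2\kappa h_\mu\le2$. By the chain rule for test functions, every limiting subjet $(p,M_2)$ of $w$ satisfies
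$$|p|\ge\mu/2,\qquad \langle M_2p,p\rangle\le-2\kappa\mu^2|p|^2 . \tag{4.1}$$

Maximize
$$W=u(x,t)-w(y)-\frac{|x-y|^2}{2r^{1+\delta}}-\frac{(t-t_0)^2}{2r^3}$$
over $x,y\in\bar U$ and $|t-t_0|\le\frac18$. At a maximum point, $|x-y|\le Cr^{1+\delta}$. Proposition 3.1 with $\beta=\frac45$ gives $(t-t_0)^2\le Cr^3|t-t_0|^{4/5}$. Hence
$$|t-t_0|\le Cr^{5/2},\qquad |u(x,t)-u(x,t_0)|\le Cr^2 .$$

Suppose that $x,y\in U$. The theorem of sums gives $a_1=(t-t_0)/r^3\ge-Cr^{-1/2}$, and a common gradient $p$ with $\mu/2\le|p|\le C$. Take
$$\xi=\sigma(x,p),\qquad \eta=\sigma(x_0,p)=|p|^{\gamma/2-1}p .$$
Then $|\xi-\eta|\le Cr$ by (2.1). Using (4.1), we get
$$-Cr^{-1/2}\le\langle M_1\xi,\xi\rangle+C\le-2\kappa\mu^2(\mu/2)^\gamma+Cr^{1-\delta}+C .$$
But $\kappa\mu^{2+\gamma}=r^{(3+\gamma)\delta-1}\ge r^{-5/8}$, so this is impossible for small $r$.

Therefore $x$ or $y$ lies on $\partial U$, where $u(\cdot,t_0)=h$. It follows that $\max W\le Cr^{1+\delta}$. Evaluating $W$ at $y=x$ and $t=t_0$ completes the proof. ∎

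## §5. Proof of theorem A

For $(x_0,t_0)\in\bar Q_{3/4}$, define
$$E(x_0,t_0,\rho)=\inf_{\ell\text{ affine}}\ \sup_{\Omega\cap B_\rho(x_0)}|u(\cdot,t_0)-\ell| .$$

**Lemma 5.1.** *Let $0<\vartheta\le\delta/4$. For small $\rho$ with $\rho^{1-\vartheta}\le c\operatorname{dist}(x_0,\partial\Omega)$, we have*
$$E(x_0,t_0,\rho)\le C\rho^{1+\vartheta\alpha_n}.$$

**Proof.** Normalize $S(x_0)=I$ and take $r=\rho^{1-\vartheta}$. If $c$ is small, the set $U$ of proposition 4.1 is the full ball $B_r(x_0)$. The function $h$ has oscillation at most $Cr$. Theorem 1.3 and proposition 4.1 give
$$E(x_0,t_0,\rho)\le C\big(r^{1+\delta}+r(\rho/r)^{1+\alpha_n}\big)\le C\big(\rho^{1+\delta/2}+\rho^{1+\vartheta\alpha_n}\big). \qquad ∎$$

**Lemma 5.2.** *Suppose that $E(x_0,t_0,\rho)\le C\rho^{1+\alpha}$ for all $(x_0,t_0)\in\bar Q_{1/2}$ and all small $\rho$. Then (1.4) holds on $\bar Q_{1/2}$.*

**Proof.** By the ball condition, $\Omega\cap B_\rho(x_0)$ contains a ball of radius $\rho/4$. So the slopes of almost optimal affine functions at scales $\rho$ and $\rho/2$ differ by at most $C\rho^\alpha$. These functions therefore converge as $\rho\to0$ along dyadic scales. The limit $\ell_{x_0,t_0}$ has bounded slope and satisfies
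$$|u(x,t_0)-\ell_{x_0,t_0}(x)|\le C|x-x_0|^{1+\alpha}.$$
Its slope is $Du(x_0,t_0)$.

Given $(x,t)$ and $(y,s)$, let $\rho=|x-y|+|t-s|^{1/2}$. We may assume that $\rho$ is small. By proposition 3.1 with $\beta=(1+\alpha)/2$, we have $|\ell_{x,t}-\ell_{y,s}|\le C\rho^{1+\alpha}$ on $\Omega\cap B_\rho(x)$. Hence the two slopes differ by at most $C\rho^\alpha$. ∎

**Proof of theorem A.** Estimate (1.5) is proposition 3.1. Estimate (1.4) follows from lemma 5.1 with $\vartheta=\delta/4$ and lemma 5.2. ∎

**Proof of corollary B.** The functions $R^{-k}u(Rx,R^2t)$, $R\ge1$, solve the same equation and are uniformly bounded on $\bar B_1\times[-1,1]$. By theorem A, for any two points and all large $R$,
$$|Du(x,t)-Du(y,s)|\le CR^{k-1-\alpha}\big(|x-y|^\alpha+|t-s|^{\alpha/2}\big).$$
Letting $R\to\infty$ gives $u=p\cdot x+c(t)$. The equation then says that $c'=0$ in the viscosity sense, so $c$ is constant. ∎

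## §6. ∞-harmonic functions on a half ball

Write $x=(x',x_n)$ and $B_\rho^+=B_\rho\cap\{x_n>0\}$. Fix $b\in\mathbb R^{n-1}$. For $a\in\mathbb R$, set
$$q_a=(b,a),\qquad \ell_a(x)=q_a\cdot x .$$

**Proposition 6.1.** *There are absolute constants $C$ and $\beta_0\in(0,1)$ with the following property. Let $|b|\le1$, and let $v\in C(\overline{B_1^+})$ be ∞-harmonic in $B_1^+$ with $\ell_{-1}\le v\le\ell_1$. Then for each $\rho\in(0,1]$ there is $a\in[-1,1]$ such that*
$$|v-\ell_a|\le C\rho^{1+\beta_0}\quad\text{in }B_\rho^+ .$$

Our only tool is comparison with cones [CEG]. If $V$ is bounded and open, $v\in C(\bar V)$ is ∞-harmonic in $V$, and $v\le c+\lambda|\cdot-z|$ on $\partial(V\setminus\{z\})$, then the same inequality holds in $V$. This applies also to $-v$.

Let $I=[a_-,a_+]$ be an interval of length $\omega>0$, and let $A$ be an endpoint of largest modulus. Define
$$e=\frac{q_A}{|q_A|},\qquad \kappa=\frac{\sqrt{\omega|A|}}{|q_A|},\qquad x^\perp=x-(x\cdot e)e,$$
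$$P_I(T)=\{x:\ x_n\ge0,\ |x\cdot e|\le T,\ |x^\perp|\le\kappa T\}.$$
Since $\omega\le2|A|$, we have $\kappa\le\sqrt2$, and so $|x|\le\sqrt3\,T$ on $P_I(T)$. We say that $v$ is *$I$-pinched* on a set if $\ell_{a_-}\le v\le\ell_{a_+}$ there.

**Lemma 6.2.** *Let $I'\subset I$ with $|I'|\ge|I|/2$. Then $P_{I'}(T)\subset P_I(20T)$ and $P_I(T)\subset P_{I'}(20T)$. This holds for either choice of the endpoint when the two endpoints have the same modulus.*

**Proof.** Use primes for the quantities attached to $I'$. We have $|A'|\ge\omega/4$ and $|A-A'|\le\omega$, so $|A|/5\le|A'|\le|A|$. Hence $\kappa/\sqrt{10}\le\kappa'\le5\kappa$. Also $|e-e'|\le2\omega/|q_A|\le3\kappa$. Both inclusions follow. ∎

**Lemma 6.3.** *There are absolute constants $c_*,\theta_*\in(0,\frac12)$ with the following property. Let $v$ be continuous and $I$-pinched on $P_I(T)$, and ∞-harmonic in its interior. Then there is an interval $I'\subset I$ with $|I'|=(1-c_*)|I|$ such that $v$ is $I'$-pinched on $P_I(\theta_*T)$.*

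**Proof.** Replacing $v$ by $-v$ if necessary, assume $A=a_+>0$. Multiplying $v$ by a constant, assume $|q_A|=1$. By a dilation, assume $T=K$, where $K$ is a large absolute constant. Write $P(T)=P_I(T)$. Then
$$e=(b,A),\qquad \kappa^2=\omega A,\qquad \omega\le\sqrt2\,\kappa,\qquad \kappa\le\sqrt2\,A .$$
On $P(T)$ we have $x_n\le(A+\kappa)T\le3AT$. So the gap $G=\ell_A-v$ satisfies
$$0\le G\le\omega x_n\le3\kappa^2T\quad\text{on }P(T),\ T\le K. \tag{6.1}$$

The boundary of $P(T)$ consists of the *flat part* $\{x_n=0\}$, on which $v=b\cdot x'$, and the *outer part*, on which $|x\cdot e|=T$ or $|x^\perp|=\kappa T$. The function $N(z)=|z|-e\cdot z\ge0$ satisfies
$$N(z)\ge\frac{|z^\perp|^2}{2|z|},\qquad\text{and}\qquad N(z)\le\frac{|z^\perp|^2}{2\,e\cdot z}\ \text{ if }e\cdot z>0 . \tag{6.2}$$

**Step 1.** *Let $\varepsilon=12\kappa^2/K$. For $x\in P(2)$ and $y\in P(K)$,*
$$v(y)-v(x)\le(1+\varepsilon)|y-x| . \tag{6.3}$$
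*Equivalently, $G(x)\le G(y)+N(y-x)+\varepsilon|y-x|$.*

By comparison with cones, it is enough to check this for $y\in\partial P(K)$. We have $v(x)=\ell_a(x)$ for some $a\in I$, and $|q_a|\le1$. This gives (6.3) on the flat part.

On the outer part, let $z=y-x$. By (6.1),
$$v(y)-v(x)\le|z|-N(z)+6\kappa^2 .$$
If $|y\cdot e|=K$, then $\varepsilon|z|\ge6\kappa^2$. If $|y^\perp|=\kappa K$, then $|z^\perp|\ge\kappa K/2$ and $|z|\le3K$, so $N(z)\ge\kappa^2K/24\ge6\kappa^2$. This proves (6.3).

**Step 2.** *Let $0<\mu<1$ and $K\ge144/\mu$. If $G(e)\ge\mu\kappa^2$, then $v\le\ell_{A'}$ on $P(\sqrt\mu/28)$, where $A'=A-2^{-10}\mu\omega$.*

Let $\eta=\sqrt\mu/2$, and let $\xi$ lie on the flat part of $P(\eta/2)$. For $y$ on the outer part of $P(2)$, put $z=y-\xi$. Then $|z|\le4$ and
$$v(y)-v(\xi)=|z|-N(z)-G(y).$$
There are three cases.

- If $|y^\perp|\ge\eta\kappa$, then $N(z)\ge\mu\kappa^2/128$ by (6.2).
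- If $y\cdot e=-2$, then $N(z)\ge1\ge\kappa^2/2$.
- If $y\cdot e=2$ and $|y^\perp|<\eta\kappa$, then step 1 and (6.2) give
$$G(y)\ge G(e)-N(y-e)-2\varepsilon\ge\mu\kappa^2\big(1-\tfrac18-\tfrac14\big).$$

In all cases $v(y)-v(\xi)\le(1-2^{-9}\mu\kappa^2)|z|$. Since
$$|q_{A'}|\ge|q_{A'}|^2=1-(A^2-A'^2)\ge1-2^{-9}\mu\kappa^2,$$
we obtain
$$v(y)\le v(\xi)+|q_{A'}|\,|y-\xi| . \tag{6.4}$$
This also holds on the flat part, because $|b|\le|q_{A'}|$. By comparison with cones it holds on all of $P(2)$.

Given $y\in P(\eta/14)$, take $\xi=y-(y_n/A')q_{A'}$. Since $A'\ge A/2$, we have $y_n/A'\le6\eta/14$, and hence $\xi$ lies on the flat part of $P(\eta/2)$. For this $\xi$, the right side of (6.4) equals $\ell_{A'}(y)$.

For the remaining steps we fix $c_0=2^{-13}$ and $c_1=c_0/4$.

**Step 3.** *Suppose that $a_-\ge-(1-c_0)A$ and $G(e)\le c_1\kappa^2/20$. If $K$ is large, then $v\ge\ell_{a}$ on $P(c_1)$, where $a=A-c_1\omega$.*

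We have $A^2-a_-^2=\omega(A+a_-)\ge c_0\kappa^2$ and $A^2-a^2\le c_0\kappa^2/2$. Hence
$$|q_a|-|q_{a_-}|\ge c_0\kappa^2/4,\qquad 1-|q_a|\le\kappa^2 . \tag{6.5}$$

Let $y\in P(c_1)$ and $x=y+q_a/2$. Then $x\in P(2)$ and $x_n\ge A/4$. The vector $e-x$ has length at most $1$. Its component along $e$ is at least $\frac14$, and $|(e-x)^\perp|\le2c_1\kappa$. By step 1 and (6.2),
$$G(x)\le\Big(\frac{c_1}{20}+8c_1^2+\frac{12}K\Big)\kappa^2\le\frac{c_1\kappa^2}4\le c_1\omega x_n .$$
That is, $v(x)\ge\ell_a(x)$.

Consider the cone $\psi(w)=\ell_a(x)-|q_a|\,|w-x|$. Since $\psi\le\ell_a$, we have $\psi\le v$ at $x$ and on the flat part of $P(K)$. Now let $w$ lie on the outer part, and put $z=x-w$.

If $|z|\ge24/c_0$, we use $v\ge\ell_{a_-}$, together with (6.1) and (6.5):
$$\psi(w)-v(w)\le\omega x_n-(|q_a|-|q_{a_-}|)|z|\le0 .$$
If $|z|<24/c_0$, then for large $K$ we must have $|w^\perp|=\kappa K$. So $N(z)\ge c_0\kappa^2K^2/192$, and
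$$\psi(w)-v(w)\le-N(z)+(1-|q_a|)|z|+G(w)\le\kappa^2\Big(-\frac{c_0K^2}{192}+\frac{24}{c_0}+3K\Big)\le0 .$$
By comparison with cones, $\psi\le v$ on $P(K)$. Finally, $\psi(y)=\ell_a(y)$.

**Step 4.** *Conclusion.*

If $a_-\ge-(1-c_0)A$, then either step 2 with $\mu=c_1/20$ or step 3 applies. In either case $I$ shrinks by a definite fraction of $\omega$.

Suppose instead that $a_-<-(1-c_0)A$. Let $\tilde I=[-A,A]$ and $\tilde v(x)=-v(-x',x_n)$. By lemma 6.2, both $v$ and $\tilde v$ are $\tilde I$-pinched on $P_{\tilde I}(K/400)$. After a further dilation we may apply steps 1 and 2 to both functions, with $\tilde I$ in place of $I$. Now $\kappa^2=2A^2$.

Let $\tilde G=\ell_A-\tilde v$ and $e^-=(-b,A)$. Then $e^-\in P_{\tilde I}(2)$, and $|e-e^-|=2|b|\le2-A^2$. By (6.3),
$$2-G(e)-\tilde G(e)=v(e)-v(e^-)\le2-A^2+2\varepsilon .$$
Thus $G(e)+\tilde G(e)\ge\kappa^2/4$, and step 2 applies with $\mu=\frac18$ to $v$ or to $\tilde v$. By lemma 6.2 again, on a box $P_I(\theta T)$ with an absolute constant $\theta$ we get
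$$v\le\ell_{(1-2c_0)A}\qquad\text{or}\qquad v\ge\ell_{-(1-2c_0)A}.$$
Since $a_-<-(1-c_0)A$, either inequality shortens $I$ by at least $c_0A\ge c_0\omega/2$.

In all cases we may enlarge the new interval within $I$ so that its length is exactly $(1-c_*)\omega$. ∎

**Proof of proposition 6.1.** Start from $I_0=[-1,1]$. Then $P_{I_0}(\frac12)\subset\overline{B_1^+}$. Let $\theta=\theta_*/20$. Lemmas 6.2 and 6.3 give nested intervals $I_j$ of length $\omega_j=2(1-c_*)^j$ such that $v$ is $I_j$-pinched on $P_{I_j}(\theta^j/2)$.

The aspect ratio $\kappa$ of this box is at least $\omega_j/2$. So the box contains $B^+_{\rho_j}$, where $\rho_j=\frac12\big(\theta(1-c_*)\big)^j$. On this half ball, $|v-\ell_a|\le\omega_j\rho_j$ for every $a\in I_j$. The proposition follows with
$$\beta_0=\frac{\log(1-c_*)}{\log\big(\theta(1-c_*)\big)} . \qquad ∎$$

## §7. Proof of theorem C

**Lemma 7.1.** *Let $\beta_1=\delta\beta_0/4$. For $(\xi,t_0)\in\bar Q_{3/4}$ with $\xi\in\partial\Omega$, and for small $\rho$, we have*
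$$E(\xi,t_0,\rho)\le C\rho^{1+\beta_1}.$$

**Proof.** Normalize $\xi=0$ and $S(0)=I$. Let $r=\rho^{1-\delta/4}$, and let $h$ be as in proposition 4.1. After a rotation, the ball condition gives
$$B_r\cap\{x_n\ge C_0r^2\}\subset\Omega\cap B_r\subset\{x_n>-C_0r^2\}.$$
Let $H=B_{r/2}^++C_0r^2e_n$. Write $d(x)=x_n-C_0r^2$ and $\ell(x)=g(0,t_0)+b\cdot x'$, where $b=D_{x'}g(0,t_0)$.

The function $h$ is Lipschitz and equals $g(\cdot,t_0)$ on $\partial\Omega\cap B_r$, and $g\in C^2$. So there is a constant $L\ge|b|$, $L\ge 1$, such that
$$|h-\ell|\le Ld+Cr^2\quad\text{on }\bar H .$$
Let $v$ be ∞-harmonic in $H$ with boundary values
$$\max\{\ell-Ld,\ \min\{h,\ \ell+Ld\}\}.$$
By the comparison principle, $|v-\ell|\le Ld$ and $|v-h|\le Cr^2$ in $H$.

After translation and scaling, proposition 6.1 applies to $v$. It gives an affine function of bounded slope that differs from $v$ by at most $Cr(\rho/r)^{1+\beta_0}$ on $H\cap B_{C\rho}$. Since $r^2\le\rho$, each point of $\Omega\cap B_\rho$ is within $Cr^2$ of this set. Together with proposition 4.1, this yields
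$$E(0,t_0,\rho)\le C\big(r^{1+\delta}+r(\rho/r)^{1+\beta_0}\big)\le C\rho^{1+\beta_1}. \qquad ∎$$

**Proof of theorem C.** Estimate (1.5) is proposition 3.1. For (1.4), let $\vartheta=\beta_1/4$ and $\alpha=\vartheta\alpha_n$. Take $(x_0,t_0)\in\bar Q_{1/2}$ and a small $\rho$.

If $\rho^{1-\vartheta}\le c\operatorname{dist}(x_0,\partial\Omega)$, lemma 5.1 gives $E(x_0,t_0,\rho)\le C\rho^{1+\alpha}$.

Otherwise $B_\rho(x_0)\subset B_{C\rho^{1-\vartheta}}(\xi)$ for some $\xi\in\partial\Omega\cap B_{3/4}$. Lemma 7.1 then gives
$$E(x_0,t_0,\rho)\le C\rho^{(1-\vartheta)(1+\beta_1)}\le C\rho^{1+\beta_1/2}\le C\rho^{1+\alpha}.$$
Lemma 5.2 completes the proof. ∎

**Proof of corollary D.** Regarded as a function independent of $t$, $u$ solves (1.3) with $\gamma=2$. Cover $\bar\Omega$ by finitely many small balls, rescale each to unit size, and apply theorem C. The last assertion holds because an AMLE is a viscosity solution of (1.2) ([W], corollary B). ∎

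## REFERENCES

[A] G. Aronsson, *Extension of functions satisfying Lipschitz conditions*. Ark. Mat. 6 (1967), 551–561.

[CEG] M. Crandall, L. C. Evans, R. Gariepy, *Optimal Lipschitz extensions and the infinity Laplacian*. Calc. Var. Partial Differential Equations 13 (2001), 123–139.

[CIL] M. Crandall, H. Ishii, P. L. Lions, *User's guide to viscosity solutions of second order partial differential equations*. Bull. Amer. Math. Soc. 27 (1992), 1–67.

[CW] M. Crandall, P.-Y. Wang, *Another way to say caloric*. J. Evol. Equ. 3 (2003), 653–672.

[ESa] L. C. Evans, O. Savin, *$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions*. Calc. Var. Partial Differential Equations 32 (2008), 325–347.

[ESm] L. C. Evans, C. Smart, *Everywhere differentiability of infinity harmonic functions*. Calc. Var. Partial Differential Equations 42 (2011), 289–299.

[G] E. Giusti, Direct methods in the calculus of variations. World Scientific, 2003.

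[H1] G. Hong, *Boundary differentiability of infinity harmonic functions*. Nonlinear Anal. 93 (2013), 15–20.

[H2] G. Hong, *Counterexample to $C^1$ boundary regularity of infinity harmonic functions*. Nonlinear Anal. 104 (2014), 120–123.

[IJS] C. Imbert, T. Jin, L. Silvestre, *Hölder gradient estimates for a class of singular or degenerate parabolic equations*. Adv. Nonlinear Anal. 8 (2019), 845–867.

[IL] H. Ishii, P. L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*. J. Differential Equations 83 (1990), 26–78.

[J] R. Jensen, *Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient*. Arch. Rational Mech. Anal. 123 (1993), 51–74.

[JK] P. Juutinen, B. Kawohl, *On the evolution governed by the infinity Laplacian*. Math. Ann. 335 (2006), 819–851.

[JS] T. Jin, L. Silvestre, *Hölder gradient estimates for parabolic homogeneous $p$-Laplacian equations*. J. Math. Pures Appl. 108 (2017), 63–87.

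[K] N. V. Krylov, *Boundedly inhomogeneous elliptic and parabolic equations in a domain*. Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983), 75–108.

[L] P. Lindqvist, Notes on the infinity Laplace equation. SpringerBriefs in Mathematics, Springer, 2016.

[LLYZ] S.-C. Lee, Y. Lian, H. Yun, K. Zhang, *Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity*. Preprint, 2025.

[O] OpenAI, *Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions*. Preprint, October 2026, github.com/openai/math.

[PV] M. Portilheiro, J. L. Vázquez, *Degenerate homogeneous parabolic equations associated with the infinity-Laplacian*. Calc. Var. Partial Differential Equations 46 (2013), 705–724.

[S] O. Savin, *$C^1$ regularity for infinity harmonic functions in two dimensions*. Arch. Ration. Mech. Anal. 176 (2005), 351–361.

[W] C. Y. Wang, *The Aronsson equation for absolute minimizers of $L^\infty$-functionals associated with vector fields satisfying Hörmander's condition*. Trans. Amer. Math. Soc. 359 (2007), 91–113. Statements are numbered as in arXiv:math/0307198.

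[WY] C. Y. Wang, Y. Yu, *$C^1$-boundary regularity of planar infinity harmonic functions*. Math. Res. Lett. 19 (2012), 823–835.
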